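# Blow-up with bounded vorticity for the 3D ideal magneto-hydrodynamics equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vorticity alone does not control the regularity of ideal incompressible MHD flows. On $\mathbb R^2\times\mathbb T$ we construct an unforced solution with smooth finite-energy data whose current density becomes unbounded in finite time, while $u$, $b$ and $\nabla\times u$ stay bounded. For flows periodic in one direction, this answers a question of Chen, Miao and Zhang in the negative.

## 1. Introduction

This paper concerns the ideal incompressible magneto-hydrodynamics (MHD) equations

$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=b\cdot\nabla b,\\
\partial_tb+u\cdot\nabla b=b\cdot\nabla u,\\
\nabla\cdot u=\nabla\cdot b=0,\qquad (u,b)|_{t=0}=(u_0,b_0),
\end{cases}\tag{1.1}
$$

on $\Omega=\mathbb R^2\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. The unknowns are the velocity $u$, the magnetic field $b$ and the total pressure $p$.

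By the theorem of Beale, Kato and Majda [3], a smooth Euler flow persists as long as $\int\|\nabla\times u\|_\infty dt$ is finite. Caflisch, Klapper and Steele [5] obtained the same conclusion for (1.1) under the condition

$$
\int_0^T\big(\|\nabla\times u\|_\infty+\|\nabla\times b\|_\infty\big)dt<\infty. \tag{1.2}
$$

Later refinements such as [6] weaken the norm but keep both terms.

Dissipation makes the second term unnecessary. For the viscous and resistive system, He and Xin [12] and Zhou [17] found criteria involving only $u$. Chen, Miao and Zhang [7] then proved continuation under the condition that

$$
\lim_{\epsilon\to0}\ \sup_{j\in\mathbb Z}\int_{T-\epsilon}^T\|\Delta_j(\nabla\times u)\|_\infty dt \tag{1.3}
$$

is small, where $\Delta_j$ are the Littlewood–Paley projections. They asked whether a similar result holds for the ideal equations [7, Remark 1.3]. Lei and Zhou [14] showed that resistivity alone suffices for a vorticity criterion. For (1.1) itself, Cobb and Fanelli [8] proved continuation when $\nabla^2u\in L^1_tL^\infty_x$.

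Smooth Euler flows are now known to blow up [15, 16, 2]. These flows solve (1.1) with $b=0$, but their vorticity is necessarily not in $L^1_tL^\infty_x$, so they leave the question open.

Our construction uses a magnetic field tangent to helices. Magnetic tension then acts like buoyancy, with a gravity that points toward the axis and vanishes on it. The axisymmetric analogue of this reduction is well known; see [13]. We follow one particle which reaches the axis at the singular time. Near it, the interchange instability amplifies a large number of nested layers. Their strains add up at the particle and steepen the magnetic field, but their vorticities do not add up. The steeper field amplifies the next family of layers, and so on. Since the gravity vanishes at the singular time, the amplification lasts long enough to use so many layers that each carries very little vorticity.

Several ingredients come from earlier work. Cascades of layers were developed by Córdoba, Martínez-Zoroa and their collaborators [9, 10], and by Alpöge and Buckmaster [1]. The accumulation of strain over many scales is central in [4, 11]. From [15] we take the use of a sequence of exact solutions, and of a one-sided bound on the pressure Hessian to obtain coercivity.

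The main new difficulty is that the layers lie in an unstable stratification which amplifies errors much faster than it amplifies the layers. We remove these errors by changing the initial data. A weighted estimate (Lemma 2.3) shows that the change is small in every Sobolev norm.

Our result is the following.

**Theorem 1.1.** *There are $T\in(0,\infty)$, divergence-free fields $u_0\in\bigcap_kH^k(\Omega)$ and $b_0\in C_c^\infty(\Omega)$, and a solution $(u,b)\in\bigcap_kC^1([0,T);H^k(\Omega))$ of (1.1) such that*

$$
\sup_{0\le t<T}\big(\|u(t)\|_\infty+\|b(t)\|_\infty+\|\nabla\times u(t)\|_\infty\big)<\infty,
\qquad
\limsup_{t\to T}\|\nabla\times b(t)\|_\infty=\infty .
$$

*In particular, the solution cannot be continued past $T$ in $H^k$ for any $k>5/2$.*

**Remark 1.1.** For this solution the limit (1.3) is zero, and the current cannot be removed from (1.2). No bound on the vorticity in $L^q_tL^\infty_x$, $1\le q\le\infty$, implies continuation. The scaling $(u,b)\mapsto\delta(u,b)(\delta t,x)$ makes the vorticity as small as we wish.

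**Remark 1.2.** Periodicity in $x_3$ is used in an essential way. The theorem gives a solution on $\mathbb R^3$ with bounded derivatives of all orders before time $T$, but it does not give one of finite energy on $\mathbb R^3$.

**Notation.** The letters $C,c$ denote positive constants independent of the large parameters introduced below. We write $x_\perp=(x_1,x_2,0)$ and $(\xi\otimes\zeta)v=\xi\,(\zeta\cdot v)$. The Leray projector is $\mathbb P$, its range is $L^2_{\rm div}$, and $\mathbb Q=I-\mathbb P$. Matrix inequalities are inequalities of quadratic forms. Gevrey always means Gevrey of order two.

## 2. Preliminaries

Let $h(x)=(-x_2,x_1,1)$, so that $h\cdot\nabla h=-x_\perp$. The flow of $h$ consists of screw motions. We call a function, field or map *symmetric* if it is equivariant under these motions and under $R=\operatorname{diag}(-1,1,-1)$. A symmetric object is determined by its values on the slice $a_3=0$, on which we write $y=(a_1,a_2)$.

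Let $\theta(a)=\Pi(a)^2$, where $\Pi$ is smooth, symmetric and supported in $|a_\perp|\le1$. Consider symmetric maps $X(t,a)$ with $X-\mathrm{id}\in\bigcap_kC^2_tH^k$, and put $F=DX$. Suppose that

$$
\ddot X+\theta X_\perp=-(\nabla p)\circ X,\qquad \det F=1. \tag{2.1}
$$

Then $X(t)$ is a diffeomorphism, being a proper local diffeomorphism homotopic to the identity. The fields

$$
u=\dot X\circ X^{-1},\qquad b=(\Pi\circ X^{-1})\,h \tag{2.2}
$$

solve (1.1), because $u$ commutes with $h$ and $b\cdot\nabla b=-(\theta\circ X^{-1})x_\perp$. We do not require $X(0)=\mathrm{id}$.

For any map $X$ with invertible $F$, set

$$
A=\dot FF^{-1},\quad G=F^{-T}\nabla\theta,\quad \mathbf n=G/|G|,\quad H=-(\ddot FF^{-1})^T-G\otimes X_\perp .
$$

The vector $\mathbf n$ will always be multiplied by a positive power of $|G|$. For a solution, $A$ is the velocity gradient and $H=\nabla^2p+\theta\operatorname{diag}(1,1,0)$. By symmetry, $X(t,0)=\ell(t)e_2$ for a scalar function $\ell$. Moreover $F(t,0)$ commutes with $R$ and maps $e_3$ to $h(\ell e_2)$.

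We use (2.1) in the integrated form

$$
\mathcal E(X):=\mathbb P\Big[F^T\dot X+\int_0^t\theta F^TX_\perp\,dt'\Big]-\mathbf m=0,\qquad \mathcal D(X)=0. \tag{2.3}
$$

Here $\mathbf m$ is a fixed symmetric field with $\nabla\times\mathbf m(0)=0$, and $\mathcal D(X)$ is the $L^2$ gradient field with divergence $\det F-1$. At $a=0$, both $\nabla\theta$ and $F^TX_\perp$ are parallel to $e_2$. Taking the curl of (2.3) therefore gives

$$
A(t,0)=A(t,0)^T\quad\text{for every symmetric solution.} \tag{2.4}
$$

Discarding gradients, and using the Piola identity, we have for any $X$ and $\xi$

$$
\begin{aligned}
\mathcal E(X+\xi)-\mathcal E(X)&=\mathbb P\Big[F^T\dot\xi-\dot F^T\xi+D\xi^T\dot\xi-\nabla\theta\int_0^t\big(X_\perp\cdot\xi+\tfrac12|\xi_\perp|^2\big)dt'\Big],\\
\mathcal D(X+\xi)-\mathcal D(X)&=\mathbb Q\int_0^1\operatorname{adj}(F+\varsigma D\xi)\,\xi\,d\varsigma .
\end{aligned}\tag{2.5}
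$$

Let $P(t)\in(0,1]$ be a nondecreasing weight on $[0,T]$. For $\rho\ge1$ define

$$
|f|_\rho=\sum_{k\ge0}\frac{\rho^{-k}}{(k!)^2}\|\nabla^kf\|_{L^\infty_{t,a}},\qquad
[f]_\rho=\sum_{k\ge0}\frac{\rho^{1-k}}{(k!)^2}\sup_t\frac{\|\nabla^kf\|_2}{P},
$$

$$
\|f\|_\rho=\rho^2\sup_t\frac{\|f\|_2}{P}+[\nabla f]_\rho,\qquad \|f\|_{\rho,i}=\sum_{l\le i}\|\partial_t^lf\|_\rho .
$$

**Lemma 2.1.** *For symmetric tensor fields,*

$$
|f|_{2\rho}\le C[f]_\rho,\qquad [f_1f_2]_\rho\le C[f_1]_\rho[f_2]_\rho,\qquad [f_1f_2]_\rho\le C|f_1|_\rho[f_2]_\rho .
$$

*Moreover $\|\mathbb Pf\|_\rho\le\rho^2\sup_t\|f/P\|_2+C[\nabla\times f]_\rho$. The same bound holds for $\mathbb Qf$ with $\nabla\cdot f$ in place of the curl.*

*Proof.* The functions $|\nabla^kf|$ are invariant under screw motions. The two-dimensional Sobolev inequality on the slice thus gives $\|f\|_\infty\le C\rho\sum_{i\le2}\rho^{-i}\|\nabla^if\|_2$, and the first bound follows. For products, use Leibniz' rule. In the second bound, put the factor with $j\le k/2$ derivatives in $L^\infty$ and use $\binom kj\ge2^j$. The last assertions follow from Plancherel's theorem. ∎

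We say that $X$ is *$(B,\lambda)$-regular* if the quantities $\|X-\mathrm{id}\|_\infty$, $\|F^{-1}\|_\infty$, $|\theta|_\lambda$, $|\nabla\theta|_\lambda$ and $|\partial_t^iF|_\lambda$, $i\le2$, are all at most $B$.

**Lemma 2.2 (Correction).** *Let $B\ge2$, $B^{-1}\le T\le1$ and $\dot P\le BP$. Let $X$ be symmetric and $(B,\lambda)$-regular. Suppose that*

$$
\|P\dot v\|_{L^2_tL^2}\le B\,\big\|P\,\mathbb PF^T(\ddot\xi+H\xi)\big\|_{L^2_tL^2},\qquad \xi=Fv, \tag{2.6}
$$

*for all $v\in C^2([0,T];L^2_{\rm div})$, symmetric or not, with $v(T)=\dot v(T)=\dot v(0)=0$. There are absolute constants $C_1,C_2$ such that, if*

$$
\delta:=\|\mathcal E(X)\|_{\lambda,1}+\|\mathcal D(X)\|_{\lambda,2}\le B^{-C_2},
$$

*then (2.3) has a symmetric solution $X+\xi$ with $\|\xi\|_{\rho,2}\le B^{C_1}\delta$, where $\rho=B^{C_1}\lambda$.*

*Proof.* Let $\mathcal Lv$ be the linear part of the first line of (2.5) at $\xi=Fv$:

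$$
\mathcal Lv=\mathbb P\Big[F^TF\dot v+(F^T\dot F-\dot F^TF)v-\nabla\theta\int_0^tX_\perp\cdot Fv\,dt'\Big].
$$

For $\varphi\in C_c^\infty((0,T);L^2_{\rm div})$, put $V=-\int_t^T\varphi$ and $\zeta=FV$. Integration by parts gives the formal adjoint

$$
\mathcal L^*\varphi=-\mathbb PF^T(\ddot\zeta+H^T\zeta).
$$

The matrix $F^T(H-H^T)F$ represents the curl of $\partial_t\mathcal E(X)$, so $|H-H^T|\le B^C\delta$. Since $\|PV\|_{L^2L^2}\le\|P\varphi\|_{L^2L^2}$, (2.6) implies $\|P\varphi\|_{L^2L^2}\le2B\|P\mathcal L^*\varphi\|_{L^2L^2}$.

By duality, $\mathcal Lv=f$ has a solution with $\|v/P\|_{L^2L^2}\le2B\|f/P\|_{L^2L^2}$. The operator $\mathcal M=\mathbb PF^TF$ is invertible on $L^2_{\rm div}$, so the equation also bounds $\dot v/P$. Thus $\mathcal L$ maps the weighted space $H^1_tL^2_{\rm div}$ onto the weighted space $L^2_tL^2_{\rm div}$, with a right inverse of norm at most $B^C$.

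Let $\mathcal L^\dagger$ be the Hilbert adjoint for these spaces, and set

$$
\mathcal T=\mathcal L\mathcal L^\dagger,\qquad \mathcal R=\mathcal L^\dagger\mathcal T^{-1}.
$$

Then $\|\mathcal T^{-1}\|\le B^C$, and $\mathcal R$ is a right inverse which preserves symmetry.

Translations are unitary on both spaces. Hence the $j$-fold commutators of $\mathcal L$, $\mathcal L^\dagger$ and $\mathcal T$ with $\nabla$ have norm at most $B^C(C\lambda)^j(j!)^2$. By difference quotients, $z=\mathcal T^{-1}f$ is smooth in space, and

$$
\|\nabla^kz\|\le B^C\Big(\|\nabla^kf\|+\sum_{j=1}^k\binom kj(C\lambda)^j(j!)^2\|\nabla^{k-j}z\|\Big).
$$

The weights in $\|\cdot\|_\rho$ are $\mathsf w_0=\rho^2$ and $\mathsf w_k=\rho^{2-k}/((k-1)!)^2$. They satisfy

$$
\binom kj(j!)^2\mathsf w_k\le(4/\rho)^j\mathsf w_{k-j}.
$$

Multiply the preceding inequality by $\mathsf w_k$ and sum over a finite range of $k$. For $\rho=B^{C_1}\lambda$ the commutators are absorbed. The same argument applies to $\mathcal M^{-1}$, and shows that multiplication by the coefficients is bounded. Using the equation $\mathcal Lv=f$ and its time derivative to estimate $\dot v$ and $\ddot v$, we obtain

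$$
\|\mathcal Rf\|_{\rho,2}\le B^C\|f\|_{\rho,1}.
$$

Let $\mathcal N_1(\xi)$ and $\mathcal N_2(\xi)$ be the nonlinear parts of the two lines of (2.5). The curl of $D\xi^T\dot\xi$ and the divergence of $\mathcal N_2$ contain only first spatial derivatives of $\xi$ and $\dot\xi$. By Lemma 2.1, on the ball $\|\xi\|_{\rho,2}\le\delta'\le1$ these maps have Lipschitz constant at most $B^C\delta'$, with values in $\|\cdot\|_{\rho,1}$ and $\|\cdot\|_{\rho,2}$ respectively. Also $|\partial_t^i(\det F-1)|_{2\lambda}\le C\delta$ for $i\le2$.

It suffices to find $v$, with $\xi=Fv$, such that

$$
\mathbb Qv=-\mathcal D(X)-\mathbb Q[(\det F-1)v]-\mathcal N_2(\xi),\qquad
\mathbb Pv=-\mathcal R\big(\mathcal E(X)+\mathcal L\mathbb Qv+\mathcal N_1(\xi)\big).
$$

After substituting the first equation into the second, this is a contraction on a ball of radius $B^C\delta$. ∎

We now fix the parameters for one stage of the construction. For a large number $g$, set

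$$
\begin{gathered}
\tau=g^{-1/3},\qquad K=\log^2g,\qquad M=\exp(\log^{3/4}g),\\
S=\tau^{-3/4},\qquad \sigma=\tau^{1.01},\qquad \varepsilon=\exp(-\tau^{-0.01}).
\end{gathered}\tag{2.7}
$$

Thus $K^C\ll M\ll\tau^{-c}$ and $e^{CM}\ll\varepsilon^{-c}$ for all fixed $C,c$. We use the backward time $s=(T-t)/\tau$. Define

$$
\gamma(s)=K^{-6}(1+K^{-12}s)^{2/5},\qquad P=\exp\Big(-\int_K^s\gamma\Big)\quad(K\le s\le S).
$$

Extend $P$ by constants to $s\le K$ and $s\ge S$. Then

$$
P\le\exp(-\tau^{-1.04})\quad\text{for } s\ge S. \tag{2.8}
$$

Throughout, $\mathfrak g(s)$ is a $C^1$ function with $\mathfrak g(0)=0$ and $|\mathfrak g'-1|\le1/100$. It represents the gravity. We put $\hat G=\tau^3G$ and $\hat X=X_\perp/\tau$.

**Lemma 2.3 (Weighted estimate).** *Let $X$ be $(B,\lambda)$-regular, with $B\ge\tau^{-1}$ and $c\le T\le1$. Assume that*

*(a) $H\le\kappa(t)I$, where $\kappa\ge0$ and $\|A(0)\|_\infty+\int_0^T\kappa\,dt\le1/(8T)$.*

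*Then (2.6) holds for the weight $1$, with constant $B^C$. For large $g$ it also holds for the weight $P$ above, with constant $B^C$, provided that in addition*

*(b) $\tau|A|+\tau^2|\ddot FF^{-1}|\le\tau^{0.9}$ and $|\hat G|^{1/2}|\hat X-\mathfrak g\mathbf n|\le\tau^{0.1}$ for $K\le s\le S$;*

*(c) $|\dot X|\le C$, and $|\hat G|\le C$ at $s=K$.*

*Proof.* Primes denote $\partial_s$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2(\Omega)$. Put

$$
\hat H=\tau^2H,\quad f=\mathbb PF^T(\xi''+\hat H\xi),\quad Q=\langle\xi',\xi\rangle,\quad
\mathcal S=B^C\|Pf\|_{L^2L^2}\sup_sP\|\xi\|.
$$

At $s=0$ we have $\xi=\xi'=0$. At $s=T/\tau$ we have $|Q|\le\tau\|A(0)\|_\infty\|\xi\|^2$. Moreover

$$
Q'=\|\xi'\|^2-\langle\hat H\xi,\xi\rangle+\langle f,v\rangle. \tag{2.9}
$$

By (a), on any interval $[s^-,s^+]$,

$$
\int\langle\hat H\xi,\xi\rangle\,ds+\tau\|A(0)\|_\infty\sup\|\xi\|^2\le\frac{\tau}{4T}\|\xi(s^-)\|^2+\frac14\int\|\xi'\|^2ds. \tag{2.10}
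$$

For either weight, $P\|\xi(s)\|\le\int_0^sP\|\xi'\|$, and $\dot v=F^{-1}(\dot\xi-A\xi)$. It is therefore enough to prove

$$
\int_0^{T/\tau}P^2\|\xi'\|^2ds\le\mathcal S. \tag{2.11}
$$

For the weight $1$, this follows by integrating (2.9) and using (2.10).

For the other weight, introduce the scalar functions

$$
\phi=|\hat G|^{1/2}\int_0^s\hat X\cdot\xi\,ds',\qquad
\zeta=|\hat G|^{1/2}\,\mathbf n\cdot\xi,\qquad
\varrho=|\hat G|^{1/2}(\hat X-\mathfrak g\mathbf n)\cdot\xi .
$$

The definition of $H$ gives

$$
F^T(\xi''+\hat H\xi)=(F^T\xi'-F'^T\xi)'-\tau^2\nabla\theta\,(X_\perp\cdot\xi).
$$

Since $\nabla\theta$ does not depend on time, we may integrate this from $0$ to $s$ and pair it with $v(s)$. We obtain

$$
\langle\phi,\zeta\rangle=Q-\langle F'F^{-1}\xi,\xi\rangle-\Big\langle\int_0^sf,\,v\Big\rangle. \tag{2.12}
$$

Set $\mathsf s=s+K^{12}$ and

$$
\mathcal Q=Q-\alpha_1\|\xi\|^2-\alpha_2\|\phi\|^2,\qquad
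\alpha_1=\frac\gamma2+\frac1{8\mathsf s},\qquad
\mathfrak g\alpha_2=\frac\gamma2-\frac1{8\mathsf s}.
$$

Both coefficients are positive because $\gamma\mathsf s\ge K^6$.

*The interval $[0,K]$.* Let $I_0=\int_0^K\|\xi'\|^2$. By (2.9) and (2.10), $Q(K)\ge\frac34I_0-\mathcal S$. Conditions (b) and (c) give $|\hat G(K)|^{1/2}|\hat X(s)|\le CK$ for $s\le K$. Hence $\|\xi(K)\|^2\le KI_0$ and $\|\phi(K)\|^2\le CK^5I_0$. Therefore

$$
\mathcal Q(K)\ge\tfrac12I_0-\mathcal S. \tag{2.13}
$$

*The interval $[K,S]$.* Since $\dot G=-A^TG$, condition (b) gives $|\varrho|\le\tau^{0.1}|\xi|$ and

$$
\phi'=\mathfrak g\zeta+\varrho+O(\tau^{0.9})\phi,\qquad
-\langle\hat H\xi,\xi\rangle=\mathfrak g\|\zeta\|^2+\langle\varrho,\zeta\rangle+O(\tau^{0.9})\|\xi\|^2 .
$$

Use (2.9), (2.12) and $\alpha_1+\mathfrak g\alpha_2=\gamma$, and complete two squares. This gives

$$
\begin{aligned}
\mathcal Q'-2\gamma\mathcal Q={}&\|\xi'-\gamma\xi\|^2+\mathfrak g\Big\|\zeta-\frac{\gamma}{\mathfrak g}\phi\Big\|^2
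+\Big(\frac{\gamma}{4\mathsf s}-\alpha_1'\Big)\|\xi\|^2
+\Big(-\frac{\gamma}{4\mathfrak g\mathsf s}-\alpha_2'\Big)\|\phi\|^2\\
&+\Big\langle\varrho,\ \zeta-\frac\gamma{\mathfrak g}\phi+\frac{\phi}{4\mathfrak g\mathsf s}\Big\rangle
+O\big(\tau^{0.9}(1+\gamma)\big)\Big(\|\xi\|^2+\frac{\|\phi\|^2}{\mathfrak g}\Big)+\mathsf f .
\end{aligned}
$$

Here $\mathsf f$ collects the terms containing $f$, and $\int P^2|\mathsf f|\le\mathcal S$.

We have $\gamma'=2\gamma/(5\mathsf s)$ and $\mathfrak g'/\mathfrak g\ge0.98/s$. So the coefficients of $\|\xi\|^2$ and $\|\phi\|^2$ on the first line are at least $0.05\gamma/\mathsf s$ and $0.03\gamma/(\mathfrak g\mathsf s)$. The first two terms on the second line are absorbed by Young's inequality, because

$$
\tau^{0.9}(1+\gamma)+\tau^{0.2}/\mathfrak g+\tau^{0.1}/\mathsf s\ll\gamma/\mathsf s\qquad(K\le s\le S).
$$

Since $P'=-\gamma P$, we conclude that

$$
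P(S)^2\mathcal Q(S)\ge\mathcal Q(K)+\int_K^SP^2\Big(\|\xi'-\gamma\xi\|^2+\frac{\gamma}{40\mathsf s}\|\xi\|^2\Big)ds-\mathcal S. \tag{2.14}
$$

*The interval $[S,T/\tau]$.* Here $P$ is constant. We have $Q(S)\ge\mathcal Q(S)+\alpha_1\|\xi(S)\|^2$ and $\alpha_1\ge\tau/(4T)$. Thus (2.9) and (2.10) yield

$$
P(S)^2\mathcal Q(S)+\frac34\int_S^{T/\tau}P^2\|\xi'\|^2ds\le\mathcal S .
$$

Together with (2.13) and (2.14), this proves (2.11). ∎

The last lemma provides the profile of one layer. In it, $s\in[0,\infty)$, a dot or $\partial$ means $-\partial_s$, and $r=\sqrt{1+s}$. Let $\Lambda,m_1,m_2$ be positive $C^1$ functions with

$$
m_1=\Lambda^2\big(1+O(\tau^{1/5})\big),\qquad m_2=\Lambda^{-2},\qquad |\dot m_i|\le K^2m_i .
$$

Put $\mathsf M=\operatorname{diag}(m_1,m_2)$ and $\beta=\mathfrak g/\Lambda$. For $z\in\mathbb R\times\mathbb T$, consider

$$
(\partial+w\cdot\nabla)\mathsf Mw+\nabla\mathsf q=\beta\vartheta e_2,\qquad
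(\partial+w\cdot\nabla)\vartheta=w_2,\qquad \nabla\cdot w=0. \tag{2.15}
$$

The symbol $\eta$ denotes a function of the form $K^C\exp(-c(s-K/2)_+^{3/2})$, where $C$ and $c$ may change from line to line. It satisfies

$$
\int_0^\infty\eta\,ds\le K^C,\qquad \eta\le K^CP,\qquad \eta\le\tau^{100}\ \ (s\ge K),\qquad \eta(S)\le\varepsilon^2P(S).
$$

For a holomorphic function $f(z,\alpha)$, periodic in $z_2$, and a fixed radius $r_0$, let $f^\sharp(x)$ be the supremum of $|f|$ over $|z_1-x|\le r_0$, $|\operatorname{Im}z_2|\le r_0$, $|\alpha|\le2$. We write $f=O_\sharp(\delta)$ if $\|f^\sharp\|_{L^2(\mathbb R)}\le\delta$. This also bounds $f$ and its derivatives pointwise.

**Lemma 2.4 (One layer).** *There are absolute constants $c_0,c_1>0$ with the following property. Suppose that for some $s^\flat\in[0,K/2]$,*

$$
|\log\Lambda|\le2c_0\quad(s\ge s^\flat),\qquad
\Lambda\ge\tfrac12\exp\Big(c_0c_1\int_s^{s^\flat}r\Big)\quad(s\le s^\flat). \tag{2.16}
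$$

*Then, for large $g$, (2.15) has a solution depending holomorphically on an amplitude $\alpha$. It vanishes for $\alpha=0$, is real for real arguments, and is equivariant under the reflections in $z_1$ and $z_2$. Furthermore:*

*(i) The functions $\vartheta$, $m_1w$, $\partial(m_1w)$ and $\mathsf q$ are $O_\sharp(\sigma\eta)$. Their parts of order at least two in $\alpha$ are $O_\sharp(\sigma^2\eta)$.*

*(ii) The linear part of $(\vartheta,w_2,\mathsf q)$ is $\sigma\alpha$ times the average over $k\in[2,2.1]$ of*

$$
\big(-d_k\sin z_2,\ -\dot d_k\sin z_2,\ k^{-2}\partial(m_1\dot d_k)\cos z_2\big)\cos kz_1 .
$$

*Here $W_k=(m_1+m_2k^2)\dot d_k$ satisfies $\dot W_k=\beta k^2d_k$, and*

$$
\begin{gathered}
0<d_k\le C,\qquad d_k(0)\ge1,\qquad 0<\dot d_k\le C\sqrt K,\\
W_k\le C\sqrt K\,r\,d_k,\qquad \dot d_k\ge c_1r\,d_k\ \ (s\ge s^\flat).
\end{gathered}
$$

*(iii) Let $Y=z+Z$ be the flow of $w$ with $Z\to0$ as $s\to\infty$. Then $\vartheta\circ Y=Z_2$, and*

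$$
DY^T\mathsf M\dot Y-e_2\int_s^\infty\beta Z_2\,ds'=\nabla\Phi_1,\qquad
Z+\tfrac12\operatorname{adj}(DZ)Z=\nabla^\perp\Phi_2 .
$$

*The functions $\partial^iZ$ and $\partial^i\Phi_2$ for $i\le2$, and $\partial^i\Phi_1$ for $i\le1$, are $O_\sharp(\sigma\eta)$ and vanish for $\alpha=0$.*

*Proof.* Take $c_0$ small and $s_*$ large, both absolute. Let $\hat s=\max(s^\flat,s_*)$ and $\bar r(s)=r(\max(s,\hat s))$. Write $w=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ and $\varpi=(m_2\partial_1^2+m_1\partial_2^2)\psi$. The system becomes

$$
\dot\varpi-\beta\partial_1\vartheta=-w\cdot\nabla\varpi,\qquad \dot\vartheta-\partial_1\psi=-w\cdot\nabla\vartheta .
$$

We seek a power series in $\sigma\alpha$, with $\psi$ odd in both variables, and $\vartheta$ even in $z_1$ and odd in $z_2$. In particular, only frequencies $k_2\ne0$ occur in $\psi$ and $\vartheta$.

At first order, take $\psi=-k^{-1}\dot d_k\sin kz_1\sin z_2$ and $\vartheta$ as in (ii). The ratio $x=W_k/d_k$ solves

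$$
\dot x=\beta k^2-x^2/(m_1+m_2k^2).
$$

For $s\ge\hat s$, the interval with endpoints $(1\pm0.02)k\sqrt{1+k^2}\,r$ is invariant as $s$ decreases, as one sees by evaluating the equation at the endpoints. Hence there is a solution which lies in this interval for all $s\ge\hat s$. It gives $0.85r\le\dot d_k/d_k\le r$ there. On $[s^\flat,\hat s]$, if this interval is nontrivial, $x$ stays between two positive absolute constants. This determines $c_1$. Normalize $d_k(\hat s)=1$. Both $d_k$ and $W_k$ increase as $s$ decreases.

By (2.16) and the concavity of $r$, we have $\int_0^{\hat s}\bar r/\Lambda\le C$. With a large constant $C'$, define

$$
\nu=0.85r\ \ (s\ge\hat s),\qquad \nu=C'\bar r/\Lambda\ \ (s<\hat s),\qquad E=\exp\Big(-\int_{\hat s}^s\nu\Big).
$$

Then $E\le C$, $\nu E\le C\sqrt K$ and $r^CE\le\eta$.

The term of order $n$ has Fourier support in $|k_1|\le2.1n$, $1\le|k_2|\le n$. Measure a Fourier mode by $\max(|\hat\varpi|/(3\bar r),|\hat\vartheta|)$. Under the linear equations, this quantity grows at a rate at most

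$$
\max\Big(\frac{|k_1|\beta}{3\bar r}+\frac{|\dot{\bar r}|}{\bar r},\ \frac{3\bar r|k_1|}{m_1k_2^2+m_2k_1^2}\Big)\le\frac{16}{17}\,n\nu .
$$

For $s\ge\hat s$ and $n\ge2$, this holds because the two entries are at most $0.72nr$ and $1.52r$. For $s<\hat s$, it holds for all $n\ge1$ by the choice of $C'$. In particular $d_k+W_k/\bar r\le CE$, which completes the bounds in (ii).

Take the norm $\ell^1_{k_2}(L^1\cap L^2)_{k_1}$ of this quantity. It is an algebra norm for convolution. Suppose that the terms of order $i<n$ are bounded by $\mathsf a_iE^i$. Then $\|\hat\psi_i\|\le C\nu\mathsf a_iE^i$, so the source at order $n$ is bounded by

$$
C\nu E^n\sum_{i+l=n}il\,\mathsf a_i\mathsf a_l .
$$

Solve from $s=\infty$ by Duhamel's formula. Since $\dot E=\nu E$, the term of order $n$ is bounded by $\mathsf a_nE^n$, with

$$
\mathsf a_n=\frac Cn\sum_{i+l=n}il\,\mathsf a_i\mathsf a_l .
$$

Because $\sum_{i+l=n}(il)^{-2}\le Cn^{-2}$, induction gives $\mathsf a_n\le cC^n/n^3$.

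By the bound on the Fourier support, passing to the $\sharp$ norm costs another factor $C^n$. The series therefore converge. Time derivatives are estimated from the equations. The nonzero $z_2$-modes of $\mathsf q$ are given by the second component of the momentum equation, and its $z_2$-mean is minus that of $m_1w_1^2$. This proves (i) and (ii).

Since $\int\sigma\eta\,ds\ll1$, the flow $Y$ is holomorphic and $Z=O_\sharp(\sigma\eta)$. The equation for $\vartheta$ gives $\vartheta\circ Y=Z_2$. The momentum equation then gives the first identity in (iii), with

$$
\Phi_1=\int_s^\infty\big(\tfrac12\dot Y\cdot\mathsf M\dot Y+\tfrac12\beta Z_2^2-\mathsf q\circ Y\big)ds'.
$$

The field $Z+\frac12\operatorname{adj}(DZ)Z$ has divergence $\det DY-1=0$. The $z_2$-mean of its first component is constant and square integrable, hence zero. Its second component is odd in $z_2$. So $\Phi_2$ is obtained by integrating the first component in $z_2$. ∎

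## 3. Proof of Theorem 1.1

We construct a sequence of solutions with rapidly increasing $g$. Use the parameters (2.7), and put $B=e^{3M}$. A symmetric solution of (2.3) on $[0,T]$ is *admissible at level $(g,\lambda)$* if it is $(B,\lambda)$-regular, $c\le T\le1/(32C_0)$, and the following two conditions hold.

**(A1)** We have $\ell(T)=-\varepsilon^2$, $|G(T,0)-ge_2|\le1$, $|G|\le3g$ and $|A|+|\ddot FF^{-1}|\le M$.

**(A2)** We have $|\dot\ell+1|\le1/100$, and $H\le\kappa(t)I$ for some $\kappa\ge0$. The following quantities are at most $C_0$:

$$
\|\dot X\|_\infty,\quad \|F(0)^{\pm1}\|_\infty,\quad \|A(0)\|_\infty,\quad \|A-A^T\|_\infty,\quad
\big\||G|^{1/2}(X_\perp-\ell\mathbf n)\big\|_\infty,\quad \int_0^T\kappa\,dt .
$$

The first solution will satisfy (A2) with $1/200$ and $C_0/2$. Each stage increases the bounds in (A2) by at most $\tau^{1/200}$, and the sum of these increments will be less than $10^{-3}$.

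The proof has six steps. Steps 2–5 describe one stage.

**Step 1. The first solution.**

Let $\chi(y)\in[0,1]$ be a radial Gevrey cutoff, equal to $1$ for $|y|\le1/2$ and supported in $|y|<1$. Extend $\bar\theta=\chi^2$ and $\bar\psi=-y_1\chi$ from the slice by screw invariance, and set

$$
\bar u=|h|^{-2}\,h\times\nabla\bar\psi .
$$

This field is symmetric. It is divergence free because $\nabla\times(h/|h|^2)$ is parallel to $h$. Near the origin, $\bar u=(a_3,-1,a_1)+O(|a|^2)$, so $\nabla\times\bar u(0)=0$.

For small $T_*$, there is a symmetric Gevrey solution $\bar X$ of (2.1), with $\theta=\bar\theta$, on $[0,2T_*]$ such that $\bar X(T_*)=\mathrm{id}$ and $\dot{\bar X}(T_*)=\bar u$. Indeed, the equations

$$
\mathbb P\big[F^T(\ddot X+\bar\theta X_\perp)\big]=0,\qquad \partial_t^2\mathcal D(X)=0
$$

express $\mathbb P\ddot X$ and $\mathbb Q\ddot X$ in terms of $\ddot X$ and its time integrals. By Lemma 2.1, this is a contraction for small $T_*$. The bounds on $\bar X$ are independent of $T_*$. We fix $C_0$ large in terms of them, and then fix $T_*$ small. Define $\mathbf m=\mathbb P(\bar F^T\dot{\bar X})|_{t=0}$. The curl of $\bar F^T\dot{\bar X}$ at $a=0$ is constant in time, so $\nabla\times\mathbf m(0)=0$.

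Let $g=g_1$ be large. Choose an odd, compactly supported Gevrey function $\Theta$ with $\Theta'(0)=1$ and $-1/g\le\Theta'\le1$. For $\lambda$ large depending on $g$, put

$$
\theta=\bar\theta+\tilde\theta,\qquad \tilde\theta=g\lambda^{-1}\Theta(\lambda y_2)\chi(\lambda^{1/2}y).
$$

Then $\Pi=\sqrt\theta$ is smooth and $\nabla\theta(0)=g_1e_2$. From now on, $\theta$ is fixed.

With this $\theta$, we have $\mathcal D(\bar X)=0$ and $\mathcal E(\bar X)=\mathbb P\int_0^t\tilde\theta\,\bar F^T\bar X_\perp$. Work on the slice and on the support of $\tilde\theta$. There $\bar F^T\bar X_\perp$ is a time-dependent multiple of $e_2$, up to $O(\lambda^{-1/2})$. Since $\Theta$ has a compactly supported primitive, $\tilde\theta e_2$ is the gradient of a symmetric function up to $O_g(\lambda^{-3/2})$. The support has area $O_g(\lambda^{-3/2})$, and each derivative costs $O_g(\lambda)$. With weight $1$, it follows that

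$$
\|\mathcal E(\bar X)\|_{C_g\lambda,1}\le C_g\,\lambda^2\lambda^{-3/2}\lambda^{-3/4}=C_g\lambda^{-1/4}.
$$

On the same set, as $\lambda\to\infty$,

$$
G=g\,\Theta'\chi\,e_2/\bar F_{22}(t,0)+o(1),\qquad \bar X_\perp=\ell e_2+o(1).
$$

For $t\le T_*+2\varepsilon^2$ we have $\ell\ge-3\varepsilon^2$. Together with $g\Theta'\ge-1$, this gives $H\le CI$ and $|G|^{1/2}|X_\perp-\ell\mathbf n|\le C$, with $C$ independent of $g$.

Lemmas 2.3 and 2.2, with weight $1$, now give an exact solution which is $o(1)$-close to $\bar X$ in $C^2_tC^1_a$. Stop it when $\ell=-\varepsilon^2$. Increase the frequency parameter until the norms $|\cdot|_\lambda$ exceed the sup norms by at most $1$. The resulting solution is admissible.

**Step 2. Growth at the central particle.**

Let $X_0$ be admissible at level $(g,\lambda_0)$. Put

$$
N=\lceil K/\sigma\rceil,\qquad \lambda_j=\lambda_0\varepsilon^{-4j},\qquad \mathfrak g=(\ell_0(t)-\ell_0(T))/\tau .
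$$

We construct $(B,\lambda_j)$-regular symmetric solutions $X_1,\dots,X_N$ on $[0,T]$, adding one layer at a time.

In Steps 2–4, time is measured in units of $\tau$ unless stated otherwise. Thus a dot means $-\partial_s$, and $A$, $H$, $G$ stand for $\tau A$, $\tau^2H$, $\tau^3G$. Errors of size $O(\varepsilon^{1/4})$ are called *negligible*. Each layer will produce errors of size $B^C\varepsilon^{1/3}$, whose sum over the stage is negligible.

Define $\Lambda_j$ by $G_j(t,0)=\Lambda_je_2$. Let $d^{(i)}$ be the average over $k$ of the functions $d_k$ of the $i$th layer, and put $\Sigma_j=\sigma\sum_{i\le j}d^{(i)}$. Part of the induction hypothesis is that $|\ell_j-\ell_0|\le j\varepsilon^3$ and, for $s\le S+1$,

$$
\log\Lambda_j=\Sigma_j+O(\tau^{1/5}),\qquad \partial\log\Lambda_j=\dot\Sigma_j+O(\tau^{0.9}). \tag{3.1}
$$

For $j=0$, this follows from (A1).

Let $s_j$ solve $\Sigma_j(s_j)=c_0$, with $s_j=0$ if $\Sigma_j(0)\le c_0$. Then $s_j$ is nondecreasing in $j$. Layer $j+1$ is given by Lemma 2.4 with

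$$
\Lambda=\Lambda_j,\qquad m_1=\Lambda_j^2/(1+\ell_j^2),\qquad s^\flat=s_j .
$$

For $s>S+1$, we extend these coefficients and $\mathfrak g$ in any way that preserves their bounds.

We check the hypotheses of that lemma. The key fact is

$$
\Sigma_j(s)\ge c_0\quad\Longrightarrow\quad\dot\Sigma_j(s)\ge c_0c_1r. \tag{3.2}
$$

Indeed, let $i\le j$ be the least index with $\Sigma_i(s)\ge c_0$. For each $l\le i$ we have $s\ge s_{l-1}$, and hence $\dot d^{(l)}\ge c_1rd^{(l)}$. Summing over $l\le i$ proves (3.2), since the remaining layers have $\dot d^{(l)}>0$.

Now (3.1) and (3.2) imply (2.16). Since $\Sigma_i-\Sigma_{i-1}\le C\sigma$, (3.2) also gives $\int_{s_{i-1}}^{s_i}r\le C\sigma$ for $i\le j$. Therefore

$$
s_j\le CK^{2/3}\le K/2 .
$$

Finally, $|\dot\Sigma_j|\le CK^{3/2}$, so $|\dot m_i|\le K^2m_i$. Thus Lemma 2.4 applies.

**Step 3. The layer and its residual.**

Write $\Lambda=\Lambda_j$, $F_c=F_j(t,0)$, $\mathsf C=F_c^TF_c$ and $\bar f=g_1/g$. By symmetry and $\det F_c=1$,

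$$
\mathsf C_{12}=\mathsf C_{23}=0,\qquad \mathsf C_{22}=\bar f^2m_2,\qquad
\mathsf C_{11}-\mathsf C_{13}^2/\mathsf C_{33}=\bar f^{-2}m_1. \tag{3.3}
$$

Set

$$
\lambda=\lambda_j\varepsilon^{-3},\qquad \mu=\varepsilon\lambda,\qquad \mathsf L=\lambda\operatorname{diag}(\bar f^{-1},\bar f).
$$

Let $\chi_1(s)$ be a smooth cutoff, equal to $1$ for $s\le S$ and to $0$ for $s\ge S+1$. On the slice, define

$$
(V_1,V_2)=\chi_1(s)\,\mathsf L^{-1}Z\big(s,\mathsf Ly;\ \alpha=\chi(\mu y)\big),\qquad
\dot V_3=-\frac{\mathsf C_{13}}{\mathsf C_{33}}\dot V_1,
$$

with $V_3=0$ for $s\ge S+1$. Let $\Xi$ be the symmetric extension of $F_cV$. It is supported in $|a_\perp|\le1/\mu$.

We compute $\mathcal E(X_j+\Xi)$ and $\mathcal D(X_j+\Xi)$ from (2.5). On the slice, make the following replacements.

- Replace $F_j$, $\nabla\theta$ and $X_{j\perp}$ by $F_c$, $g_1e_2$ and $\tau\mathfrak ge_2$. The relative error is $B^C\varepsilon^2$, because $\lambda_j/\mu=\varepsilon^2$ and $|\ell_j-\tau\mathfrak g|\le2\varepsilon^2$.
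- Drop the derivatives which fall on $\chi(\mu y)$. The relative error is $B^C\varepsilon$.
- Drop $a_3$-derivatives and the term $|\Xi_\perp|^2$, and identify $h$ with $e_3$. The relative error is $B^C/\mu$. Here we use that symmetry expresses $\partial_3$ through $y^\perp\cdot\nabla_y$ and a term of order zero.
- Drop the cutoff $\chi_1$. This costs a factor $B^C\eta(S)\le B^C\varepsilon^2P(S)$, including in the time integrals.

By (2.4), $F_c^T\dot F_c$ is symmetric. The bracket in the first line of (2.5) therefore becomes

$$
(I+DV)^T\mathsf C\dot V-\bar f^2e_2\int_s^\infty\beta V_2\,ds'+\tfrac12\nabla\big(V\cdot F_c^T\dot F_cV\big).
$$

The third component of $\mathsf C\dot V$ is zero. By (3.3) and Lemma 2.4(iii), the first two terms add up to $\lambda^{-2}\nabla\Phi_1$. The whole expression is thus a gradient.

The integral in the second line of (2.5) becomes $\int_0^1\operatorname{adj}(I+\varsigma DV)V\,d\varsigma$. Its horizontal part is $\lambda^{-2}\nabla_y^\perp\Phi_2$. Its vertical part is a screw-invariant function times $e_3$. The horizontal curl of a function is divergence free, and so is an invariant multiple of $h$.

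Now restore $\alpha=\chi(\mu y)$ and $\chi_1$ in these potentials, and extend them by screw invariance. This produces errors of the types already listed. The resulting exact gradient is removed by $\mathbb P$, and the exact divergence-free field is removed by $\mathbb Q$.

What remains is supported in $|y|\le1/\mu$ and is bounded by

$$
B^C\varepsilon\lambda^{-1}P\,f^\sharp(\lambda y_1/\bar f),\qquad \|f^\sharp\|_{L^2(\mathbb R)}\le1 .
$$

Its $L^2$ norm is therefore at most $B^C\varepsilon\lambda^{-1}(\lambda\mu)^{-1/2}P$. The profiles are holomorphic in $(z,\alpha)$, while the cutoff and the coefficients are Gevrey. Hence $k$ spatial derivatives cost at most $(B^C\lambda)^k(k!)^2$. Lemma 2.4 also supplies the required time derivatives. We obtain

$$
\|\mathcal E(X_j+\Xi)\|_{B^C\lambda,1}+\|\mathcal D(X_j+\Xi)\|_{B^C\lambda,2}
\le B^C\varepsilon(\lambda/\mu)^{1/2}=B^C\varepsilon^{1/2}. \tag{3.4}
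$$

Also, $X_j+\Xi$ is $(B^C,B^C\lambda)$-regular.

**Step 4. Pointwise bounds and the exact solution.**

Outside the support of $\Xi$, nothing has changed. On the support, $D(X_j+\Xi)$ agrees with $F_c(I+DV)$ up to $B^C\varepsilon$, together with two time derivatives. Here $\alpha$ is frozen when computing $DV$, and $\chi_1$ may be dropped. It thus suffices to study the model map $\tilde X=F_c(a+V)$, with $\nabla\theta=g_1e_2$ and gravity $\tau\mathfrak ge_2$.

Let $A_c,H_c$ be the values of $A,H$ for $X_j$ at $a=0$. Let $\mathbf e$ be the unit vector close to $e_1$ which is orthogonal to $e_2$ and $h(\ell_je_2)$. We write two-dimensional vectors and matrices in the frame $(\mathbf e,e_2)$, and extend them by zero.

In this frame, $\tilde X$ has components $\lambda^{-1}\mathsf M^{1/2}Y$, and $F_c\dot V=\lambda^{-1}\mathsf M^{1/2}w(Y)$. Using (2.4) and (2.15), we also have

$$
\ddot{\tilde X}+\bar f\,\mathfrak g\,a_2e_2=-H_c\tilde X-\lambda^{-2}\nabla_{\tilde X}\mathsf q,
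$$

up to the error from replacing $\ell_j$ by $\tau\mathfrak g$. Differentiating gives

$$
\tilde A=A_c+\mathsf M^{1/2}Dw\,\mathsf M^{-1/2},\qquad
\tilde G=\mathsf M^{-1/2}(e_2-\nabla\vartheta),\qquad
\tilde H=H_c+\mathsf M^{-1/2}D^2\mathsf q\,\mathsf M^{-1/2}.
$$

Apply Lemma 2.4(i), and use the second component of (2.15) for $\partial_2^2\mathsf q$. We find

$$
\begin{aligned}
\tilde A&=A_c+O(\sigma\eta),&
\tilde G&=\Lambda(1-\partial_2\vartheta)e_2+O(\sigma\eta),\\
\tilde H&=H_c+\mathfrak g\Lambda\,\partial_2\vartheta\;e_2\otimes e_2+O(\sigma\eta),&
\ddot{\tilde F}\tilde F^{-1}&=\ddot F_cF_c^{-1}+O(\sigma\eta).
\end{aligned}\tag{3.5}
$$

The last formula follows from the preceding two and the definition of $H$: the large terms cancel. The constants in (3.5) are independent of $j$ and of the size of $\Lambda$.

At $a=0$, the formula for $\tilde A_{22}$ and Lemma 2.4(ii) show that $\partial\log\Lambda$ increases by $\sigma\dot d^{(j+1)}+O(\sigma^2\eta)$. Since $N\sigma^2\eta\le\tau$, this propagates (3.1).

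Summing (3.5) at the centre over the previous layers gives, for the current map and up to negligible errors,

$$
|A|+|\ddot FF^{-1}|\le2M\tau+\eta\qquad\text{everywhere.} \tag{3.6}
$$

By (2.4), $A_c$ is symmetric, so the vorticity does not accumulate. On the support of the new layer, for $s\le S+1$,

$$
|A-A^T|\le\sigma\eta,\qquad |G|^{1/2}|\hat X-\mathfrak g\mathbf n|\le\sigma\eta, \tag{3.7}
$$

again up to negligible errors. At every other point, these quantities retain the values given by an earlier layer or by $X_0$. Conditions (b) and (c) of Lemma 2.3 now follow from (A1), (A2), (3.1) and (3.5)–(3.7).

It remains to bound $H$ from above. Suppose that $H_c\le\kappa_jI$ with $\kappa_j\ge0$. By (3.6),

$$
H_c+\mathfrak g\Lambda\,e_2\otimes e_2\le K^CI .
$$

Taking convex combinations, and using $\mathfrak g\ge0$ when $\delta<0$, we get

$$
H_c+\delta\,\mathfrak g\Lambda\,e_2\otimes e_2\le(\kappa_j+|\delta|K^C)I\qquad(|\delta|\le1). \tag{3.8}
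$$

Thus (3.5) gives $\tilde H\le(\kappa_j+\sigma\eta)I$ throughout the layer.

At the centre we need a better bound, since the increments there accumulate. By (3.8), the terms of order at least two in $\alpha$ cost only $\sigma^2\eta$. By Lemma 2.4(ii), the linear term is $\sigma$ times the average of

$$
-k^{-2}\,\partial(m_1\dot d_k)\,\operatorname{diag}(k^2/m_1,\,1/m_2). \tag{3.9}
$$

Put $\varkappa=m_2/m_1$, so that $m_1\dot d_k=W_k/(1+k^2\varkappa)$. Since $\dot\Sigma_j\ge0$, (3.1) gives $\dot\varkappa\le C\tau^{0.9}\varkappa$. Hence

$$
(1+k^2\varkappa)\,\partial(m_1\dot d_k)\ge\beta k^2d_k-C\tau^{0.9}\varkappa W_k .
$$

Recall that $\beta\ge cs/\Lambda$, $\varkappa\le C\Lambda^{-4}$ and $W_k\le C\sqrt K\,rd_k$. It follows that (3.9) is nonpositive for $s\ge\tau^{0.8}$. For smaller $s$, it is at most $K^C\tau^{0.9}I$. Up to negligible errors, we may therefore take

$$
\kappa_{j+1}=\kappa_j+\sigma^2\eta+\sigma K^C\tau^{0.9}\mathbf 1_{\{s\le\tau^{0.8}\}} .
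$$

Sum over the layers, add the single term $\sigma\eta$ needed away from the centre, and return to physical time. During the whole stage, $\int_0^T\kappa\,dt$ increases by at most

$$
\tau^{-1}K^C(\sigma+\tau^{1.7})\le\tau^{1/200}. \tag{3.10}
$$

So condition (a) of Lemma 2.3 holds as well.

Lemmas 2.3 and 2.2, together with (3.4), give an exact symmetric solution

$$
X_{j+1}=X_j+\Xi+\xi,\qquad \|\xi\|_{B^C\lambda,2}\le\varepsilon^{1/3}. \tag{3.11}
$$

This correction changes all the pointwise quantities above by at most $B^C\varepsilon^{1/3}$. For quantities involving $\mathbf n$, note that it changes $G$ by a small *relative* amount. Since $\Xi(t,0)=0$ and $|\xi|+|\dot\xi|\le\lambda^{-1}$, the bound on $\ell_j-\ell_0$ also propagates.

In physical time, (3.6) gives $\int_0^T\|A\|_\infty dt\le2MT+K^C$. Consequently $F^{\pm1}$, $\dot F$ and $\ddot F$ are bounded by $B/2$. At the scale $\lambda_{j+1}=\lambda/\varepsilon$, the terms with $k\ge1$ in the norms $|\partial_t^iF|_{\lambda_{j+1}}$ contribute at most $B^C\varepsilon$. Hence $X_{j+1}$ is $(B,\lambda_{j+1})$-regular. This closes the induction on $j$.

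**Step 5. The next admissible solution.**

We return to physical time. Let $g'=|G_N(T,0)|$, and use primes for the parameters associated with $g'$. Since $1\le d^{(i)}(0)\le C$, (3.1) gives

$$
\log^2g\le\log g'\le C\log^2g .
$$

In particular, $M'$ exceeds every fixed power of $g$. Thus (3.6) implies $|A|+|\ddot FF^{-1}|\le M'$. The monotonicity of $\Sigma_j$ in $j$ and $s$, together with (3.5), gives $|G|\le3g'$.

By (3.7), the vorticity in a new layer is at most $K^C\sigma/\tau=K^C\tau^{0.01}$. Likewise, $|G|^{1/2}|X_\perp-\ell\mathbf n|\le\tau^{1/2}$ there. Elsewhere these quantities have changed negligibly. So have $\dot X$, $F(0)$ and $A(0)$. With (3.10), this proves the claim about the bounds in (A2).

Finally, $\ell_N(T)$ is within $N\varepsilon^3$ of $-\varepsilon^2$. Hence there is $T'\in[T-2\varepsilon^2,T)$ with $\ell_N(T')=-\varepsilon'^2$, and $|G_N(T',0)-g'e_2|\le1$. The restriction of $X_N$ to $[0,T']$ is admissible at level $(g',\lambda')$, where $\lambda'=\lambda_N$ and

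$$
\log\lambda'=\log\lambda_0+4N\tau^{-0.01}\le\log\lambda_0+\tau^{-1.03}. \tag{3.12}
$$

**Step 6. Passage to the limit.**

Take $g_1$ sufficiently large and iterate Steps 2–5. We obtain admissible solutions $X^{(n)}$ on $[0,T_n]$, at levels $(g_n,\lambda^{(n)})$. The times $T_n$ decrease to a limit $T>0$, and $T_n-T\le4\varepsilon_n^2$.

The layers of stage $n$ vanish for $t\le T_n-2\tau_n^{1/4}$. On that interval only the corrections (3.11) contribute, and they carry the weight (2.8). By (3.12), for every $k$,

$$
\|X^{(n+1)}-X^{(n)}\|_{C^2([0,\,T_n-2\tau_n^{1/4}];H^k)}
\le C_k(\lambda^{(1)})^kN_n\exp\big(2k\tau_n^{-1.03}-\tau_n^{-1.04}\big).
$$

The right-hand side is summable. Hence $X^{(n)}$ converges, on compact subintervals of $[0,T)$ and in every $C^2_tH^k$ norm, to a symmetric solution $X$ of (2.1).

Define $(u,b)$ by (2.2). It has the regularity stated in the theorem, and $b_0$ has compact support. The bounds on $\dot X$ and $A-A^T$ in (A2) pass to the limit, so $u$ and $\nabla\times u$ are bounded on $[0,T)\times\Omega$. The field $b$ is bounded because $\Pi$ is bounded and its transported support stays in a fixed compact set.

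Let $t_n=T_n-\tau_n^{1/5}$. Then $t_n<T$ and $t_n\to T$. Since $M_n\tau_n^{1/5}\to0$, condition (A1) and the equation $\dot G=-A^TG$ give

$$
|G^{(n)}(t_n,0)|\ge g_n/2 .
$$

The layers of stage $n$ and of all later stages vanish at time $t_n$, and their corrections are negligible. Thus $|G(t_n,0)|\ge g_n/4$ for the limit solution.

At the central particle, $\Pi=1$ and $G$ is orthogonal to $h$. Therefore, at that particle,

$$
\nabla\times b=\tfrac12\,G\times h+2e_3 .
$$

It follows that $\|\nabla\times b(t_n)\|_\infty\ge g_n/8-2\to\infty$. Theorem 1.1 is proved. ∎
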